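\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\wsat}{\operatorname{wsat}}
\newcommand{\spr}{\operatorname{sp}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\se}{\mathsf e}
\newcommand{\sn}{\mathsf n}
\newcommand{\sP}{\mathsf p}
\newcommand{\sq}{\mathsf q}

\title{\scshape The set of weak saturation limits\\ in hypergraph bootstrap percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

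\begin{document}
\maketitle

\begin{abstract}
We determine which constants govern the asymptotic size of a smallest percolating set in hypergraph bootstrap percolation. These constants, called weak saturation limits, are exactly the positive upper semicomputable real numbers. Above an absolute constant, all of them already occur for graphs. The proof uses, and establishes, a version of the undecidability theorem for subgroup tests in which the gap is inverse polynomial rather than exponentially small.
\end{abstract}

\section{Introduction}
\subsection{Background}
In hypergraph bootstrap percolation, an infection spreads over the edges of a complete hypergraph by completing copies of a fixed hypergraph $F$. Two extremal questions have shaped the subject: how long the process can last, and how small a set can infect everything. For complete $F$ of uniformity at least 3, the order of the longest duration was found by Noel and Ranganathan \cite{NR}, Hartarsky and Lichev \cite{HL}, and Espuny D\'iaz, Janzer, Kronenberg and Lada \cite{EJKL}. See \cite{FMS,LNPS} for later work.

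We address the second question, which Bollob\'as \cite{Bol} introduced under the name of weak saturation. For complete $F$ the answer is known exactly \cite{Alon,Frankl,Kalai}. For general $F$, Tuza \cite{Tuza} found its order of magnitude. The existence of a leading constant was proved by Alon \cite{Alon} for graphs and by Shapira and Tyomkyn \cite{ST} for hypergraphs (see also \cite{Ter}). These proofs say little about what the constant can be.

\subsection{Model and result}
We identify an $r$-uniform hypergraph, or $r$-graph, with its edge set, and write $K_n^r$ for the complete one on $n$ vertices. Fix an $r$-graph $F$ and a set $G_0\subset K_n^r$ of infected edges. An edge becomes infected when it is the only uninfected edge of some copy of $F$. We say that $G_0$ \emph{percolates} if all of $K_n^r$ is eventually infected, and we let $\wsat(n,F)$ be the least size of a percolating $G_0$.

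The \emph{sparseness} $\spr(F)$ is the least size of a vertex set contained in exactly one edge of $F$. Tuza showed that $\wsat(n,F)=\Theta(n^{\spr(F)-1})$ when $\spr(F)\ge1$. When $\spr(F)\ge 2$, the \emph{weak saturation limit}
\[w_F=\lim_{n\to\infty}\frac{\wsat(n,F)}{n^{\spr(F)-1}}\]
exists and is positive \cite{ST}. Terekhov and Zhukovskii \cite{TZ} asked how the limits of graphs are distributed. We consider the problem in the following form.

\begin{question}\label{q}
Which real numbers are weak saturation limits?
\end{question}

Ascoli and He \cite{AH} found all rational limits of graphs. They showed that every rational number in $[3/2,\infty)$ occurs, and they left open whether any other number does.

A real number $x$ is \emph{upper semicomputable} if some Turing machine enumerates the rationals larger than $x$. Equivalently, $x$ is the infimum of a computable sequence of rationals. Our main result answers Question~\ref{q} for hypergraphs, and for graphs above an absolute constant.

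\begin{theorem}\label{thm:main}
A real number is the weak saturation limit of a hypergraph if and only if it is positive and upper semicomputable. More precisely, there is an absolute constant $x_0$ such that, for every integer $k\ge1$ and every upper semicomputable $x\ge x_0/k$, some $2k$-graph $F$ satisfies
\[\wsat(n,F)=(x+o(1))n.\]
In particular, the limits of graphs in $[x_0,\infty)$ are exactly the upper semicomputable numbers in that interval.
\end{theorem}

Thus $\sqrt2$, $\pi$ and $1-\Omega$, where $\Omega$ is Chaitin's constant, are weak saturation limits, while $\Omega$ is not. Since a bounded error term would make $w_F$ computable, the theorem also rules out Tuza's conjecture \cite{Tuza} that $\wsat(n,F)=w_Fn+O(1)$ for all graphs. We do not determine the irrational limits of graphs between $3/2$ and $x_0$, and the hypergraphs we construct are disconnected. Let us also mention that the complexity of weak saturation in finite host graphs is studied in \cite{CX}, and that computability questions for Tur\'an densities are studied in \cite{LL}.

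\subsection{Outline of the proof}
The proof has three steps. First, we express any problem of minimising the average of a local cost over finite structures of bounded degree as a weak saturation problem (Section~\ref{sec:blocks}). Each point of the structure becomes a large rigid block, and adjacent blocks are linked. A block can join the infection only after its neighbourhood has been inspected, and every attempt to cheat wastes more edges than it saves. We borrow from \cite{TZ,AH} the accounting of edges by the copy that first reaches a vertex. From \cite{AH} we also borrow the use of modified Cayley graphs, and of disjoint unions to combine several rules.

Second, we build a local problem with a prescribed value (Section~\ref{sec:value}). Its best structures are binary forests in which the nodes of height $j$ claim the first $j$ binary digits of a number. They earn a reward when the last digit is 1 and the claim comes with a certificate. Hierarchies in which rare, large structures determine late digits also appear in work on ground state energies \cite{AI,WC}.

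The difficulty is that a claim may take an uncomputably long time to confirm. A single cheap fault would spoil such a computation, so certificates must withstand faults. The subgroup tests of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV} provide such certificates, but for a claim of length $j$ they only guarantee a proportion $2^{-\poly(j)}$ of faults in a false one. This is too little to protect a digit worth $2^{-j}$. Our third step raises the guarantee to $1/\poly(j)$ (Section~\ref{sec:tests}). It relies on the theorem of Bowen, Chapman and Vidick \cite{BCV} on tailored games, which strengthens $\mathsf{MIP}^*=\mathsf{RE}$ \cite{MIP}. We combine that theorem with routing as in probabilistically checkable proofs \cite{PS}, and with a sortedness test in the spirit of \cite{EKKRV}.

\section{Proof of Theorem~\ref{thm:main}}
A \emph{configuration} is a finite non-empty set $X$ with permutations $\pi_1,\dots,\pi_d$ and a labelling by a finite set $\Sigma$. We put $\pi_{-i}=\pi_i^{-1}$ and measure distances by lengths of words in these $2d$ permutations. The \emph{$R$-view} from $x\in X$ records, for all words $u,v$ of length at most $R$, the label of $ux$ and whether $ux=vx$.

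\begin{definition}
A \emph{local problem} with parameters $d,R,C\ge1$ consists of a label set $\Sigma$ and a function $f$ from $R$-views to $\{0,\dots,C\}$. Writing $f(x)$ for the cost of the view from $x$, the \emph{value} of the problem is the infimum of $|X|^{-1}\sum_{x\in X}f(x)$ over all configurations $X$.
\end{definition}

\begin{proposition}\label{prop:blocks}
For all $d,R,C$ there is $x_0$ such that for every $x\ge x_0$ there is $s_0$ with the following property. Consider a local problem with parameters $d,R,C$, label set $\Sigma$ and value $\alpha$. Let $k\ge1$, $s\ge s_0|\Sigma|$ and $\kappa$ be integers with $|\kappa/s-x|\le1$. Then there is a $2k$-graph $F$ with $\spr(F)=2$ and
\[w_F=\frac{\kappa+\alpha}{ks}.\]
\end{proposition}

\begin{proposition}\label{prop:value}
There are absolute constants $d,R,C,c$ such that the following holds for all large integers $\ell$. Let $y\in[0,\ell^{-c}]$, and suppose that a Turing machine of description length at most $\ell$ enumerates the rationals smaller than $y$. Then some local problem with parameters $d,R,C$ and at most $\ell^{2c}$ labels has value $1-y$.
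\end{proposition}

The proof of Proposition~\ref{prop:value} uses the following variant of the subgroup tests of \cite{BCLV}.

\begin{definition}
A \emph{test} consists of words $w_1,\dots,w_m$ in finitely many generators and their inverses, together with a set of \emph{accepted} vectors in $\{0,1\}^m$. An \emph{action} assigns to each generator a permutation of a finite non-empty set $Y$. A point $y\in Y$ \emph{passes} if the vector recording which of the words fix $y$ is accepted. The action is \emph{perfect} if all points pass.
\end{definition}

\begin{proposition}\label{prop:tests}
To every Turing machine $M$, of description length $|M|$, one can associate a test with three generators so that the following hold.
\begin{enumerate}[(i)]
\item Given $M$, the words can be listed, and acceptance of a vector can be decided, in time $\poly(|M|)$.
\item If $M$ halts, then the test has a perfect action.
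\item If $M$ does not halt, then in every action the proportion of failing points is at least $1/\poly(|M|)$.
\end{enumerate}
\end{proposition}

Here and below, $\poly$ stands for a polynomial with absolute coefficients, which may change from one occurrence to the next. We now deduce the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $d,R,C,c$ from Proposition~\ref{prop:value} and then $x_0$ from Proposition~\ref{prop:blocks}. Let $x$ be upper semicomputable with $kx\ge x_0$. There are integers $p,s$, with $s$ arbitrarily large, such that
\[y:=p-skx\in[0,1/s).\]
Indeed, if $kx$ is rational we use multiples of its denominator, and otherwise we use its convergents from above. The rationals smaller than $y$ are enumerated by a machine of description length at most $\ell$, where we may take $\ell=\Theta(\log s)$ with constants depending on $x$ and $k$. Let $s_0$ correspond to $kx$ in Proposition~\ref{prop:blocks}. For large $s$ we have $y\le\ell^{-c}$ and $s\ge s_0\ell^{2c}$. The two propositions, with $\kappa=p-1$, give a $2k$-graph of sparseness 2 with $w_F=(p-y)/(ks)=x$.

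The converse is implicit in \cite{ST,Ter}, and we recall the argument. Let $F$ have $v$ vertices and sparseness $q+1\ge2$. We claim that
\begin{equation}\label{eq:inf}
w_F=\inf_{m\ge v+q}\frac{\wsat(m,F)}{q!\binom{m-v}{q}},
\end{equation}
which makes $w_F$ upper semicomputable. The terms on the right tend to $w_F$, so it suffices to bound $w_F$ by each of them.

Fix a set $Z$ of $v$ vertices of $K_n^r$. By R\"odl's theorem \cite{Rodl}, the $q$-subsets of the other vertices can be covered by $(1+o(1))\binom{n}{q}/\binom{m-v}{q}$ sets of size $m-v$. Place a smallest percolating set on the union of $Z$ with each of them. This infects all edges with at most $q$ vertices outside $Z$. Any other edge $e$ is then infected by induction on $|e\setminus Z|$. To see this, take a $(q+1)$-set lying in only one edge of $F$. Map that edge onto $e$, with the $(q+1)$-set outside $Z$, and map the rest of $F$ into $Z$. This proves \eqref{eq:inf}.
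\end{proof}

\section{Blocks and links---proof of Proposition~\ref{prop:blocks}}\label{sec:blocks}
Put $r=2k$ and
\[Q=(2d+1)^R,\quad a=200CQ+1,\quad D=800da^2,\quad t=2D+2,\quad K=d(a^2-1)+C+t.\]
Let $h=\kappa-d(a^2-1)$ and write $h-t=bs+y$ with integers $b$ and $0\le y<s$. By the choice of $x_0$, we may assume that $b$ is large in terms of $d,R,C$. By the choice of $s_0$, we may assume that $s/|\Sigma|$ is large in terms of $b$. Finally, set
\[\lambda=(\kappa+C)/s=(bs+y+K)/s\ge b.\]

\subsection{The construction}
Let $g_1=1$ and $g_{i+1}=4g_i+1$. Let $Y\subset\Z_s$ consist of the $v$ with $\lfloor (v+1)y/s\rfloor>\lfloor vy/s\rfloor$. Then $|Y|=y$, and every arc with $L$ elements contains at least $Ly/s-1$ elements of $Y$. Define a graph on $\Z_s$ by
\[H_0=\{\{v,v+g_i\}:v\in\Z_s,\ i\le b\}\cup\{\{v,v+g_{b+1}\}:v\in Y\}.\]
A \emph{type} is a pair $\tau\in\Sigma\times\{0,\dots,C\}$, whose entries are called its label and its cost $c(\tau)$. Choose disjoint sets $L_\tau$ of integers in $(g_{b+1},s/2)$ with $|L_\tau|=t+1+c(\tau)$, and let
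\[H_\tau=H_0\cup\{\{0,j\}:j\in L_\tau\}.\]
This graph has $h+1+c(\tau)$ edges. Also fix $2d$ disjoint $a$-subsets $P_{\pm1},\dots,P_{\pm d}$ of $\Z_s\setminus\{0\}$ whose union is independent in $H_0$, and hence in every $H_\tau$.

\begin{lemma}\label{lem:H}
\begin{enumerate}[(i)]
\item Let $S\subset\Z_s$ consist of $J$ maximal arcs, where $J=0$ if $S=\Z_s$. Then at least $bJ/5$ edges of $H_0$ leave $S$, and $\frac12\sum_{v\in S}\deg_{H_0}(v)\ge\lambda|S|-K-J$.
\item If a permutation $\varphi$ of $\Z_s$ maps fewer than $t$ edges of $H_{\tau'}$ to non-edges of $H_\tau$, then $\tau=\tau'$ and $\varphi$ is the identity.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\partial_g=|S\triangle(S+g)|$. The triangle inequality gives $2J=\partial_1\le\partial_{g_{i+1}}+4\partial_{g_i}$. So each of $\lfloor b/2\rfloor$ disjoint pairs of consecutive generators contributes at least $J/2$ edges leaving $S$. By the property of $Y$, the degrees in $S$ sum to at least $2b|S|+2(|S|y/s-J)$, which gives the second claim.

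(ii) Let $H^+$ be the Cayley graph of $\Z_s$ generated by $g_1,\dots,g_{b+1}$. Since $g_{i+1}>3g_i$, every 4-cycle of $H^+$ is a parallelogram. Call an edge $\{v,v+g_i\}$ with $i\le b$ \emph{broken} if its image is not in $H^+$. At most $t'=2t+C$ edges are broken.

Fix $g\in\{g_1,\dots,g_b\}$ and let $\delta_g(v)=\varphi(v+g)-\varphi(v)$. If $g'$ is another of these generators and the parallelogram $v,v+g,v+g+g',v+g'$ has no broken side, then $\delta_g(v)=\delta_g(v+g')$. The Cayley graph generated by the $b-1$ generators $g'$ is connected. A connected vertex-transitive graph of degree $\Delta$ has connectivity at least $2\Delta/3$ \cite{Wat}, so this graph stays connected after deleting $t'$ vertices and $2t'$ edges. Hence $\delta_g$ takes a single value on all $v$ for which $\{v,v+g\}$ is not broken. For any other $v$, choose $g'$ so that the other three sides of the parallelogram are unbroken. Summing along them shows that $\delta_g(v)$ has the same value.

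Taking $g=1$ gives $\varphi(v)=\varphi(0)+\mu v$, where both $\mu$ and $\mu g_b$ lie in $\{\pm g_1,\dots,\pm g_{b+1}\}$. As $s$ is large and $5g_b>g_{b+1}$, this forces $\mu=\pm1$. Thus $\varphi$ preserves cyclic distances. For $j\in L_{\tau'}$, the image of $\{0,j\}$ is therefore an edge of $H_\tau$ only if $\tau=\tau'$ and $\varphi$ preserves $\{0,j\}$. Unless $\varphi$ is the identity, this happens for at most one $j$. Since $|L_{\tau'}|>t$, we are done.
\end{proof}

A \emph{block} of type $\tau$ is an $r$-graph obtained from $H_\tau$ by replacing its vertices with disjoint $k$-sets, called \emph{classes}, and each edge with the union of its two classes. By Lemma~\ref{lem:H}(ii), a block $A$ determines its type, and hence its cost $c(A)$. It also determines its \emph{ports} $P_i(A)$, which are the sets of classes corresponding to the sets $P_i$.

An $r$-set is \emph{foreign} to $A$ if it contains a class of $A$ but is not an edge of $A$. We have the following rigidity property:
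\begin{equation}\label{eq:rigid}
\text{if a block $B\ne A$ shares a class with $A$, then at least $t$ edges of $B$ are foreign to $A$.}
\end{equation}
This follows from Lemma~\ref{lem:H}(ii) if all classes are shared, and from Lemma~\ref{lem:H}(i), applied to the shared classes, otherwise.

Let $A,A'$ be blocks that are equal or vertex-disjoint. The \emph{link} between $P_i(A)$ and $P_{-i}(A')$ consists of the $a^2$ edges $U\cup W$ with $U\in P_i(A)$ and $W\in P_{-i}(A')$. These edges are foreign to both blocks. We call this a link \emph{at} either of the two ports. It is \emph{present} in an $r$-graph that contains its edges and both blocks.

Given a configuration $X$, form $\Gamma(X)$ as follows. Take vertex-disjoint blocks $A_x$ for $x\in X$, where $A_x$ has the label of $x$ and cost $f(x)$. Then link $P_i(A_x)$ to $P_{-i}(A_{\pi_ix})$ for all $x$ and $1\le i\le d$. The \emph{pattern} of $x$ consists of the blocks of the points within distance $2R$ of $x$, together with the links among them. Its \emph{centre} is $A_x$.

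Up to isomorphism, there are finitely many $r$-graphs of the following forms. We let $F$ be their vertex-disjoint union.
\begin{enumerate}[(F1)]
\item A block.
\item A link together with its one or two blocks.
\item The union of the patterns of points $x_1,\dots,x_r$, not necessarily distinct, of a configuration $X$, together with one $r$-subset of $V(A_{x_1})\cup\dots\cup V(A_{x_r})$ that is not in $\Gamma(X)$.
\end{enumerate}

\subsection{The upper bound}
Take a configuration $X$ and remove one edge from each block and each link of $\Gamma(X)$. Add a clique on $|V(F)|$ new vertices. The result has $ks|X|+O(1)$ vertices and $\kappa|X|+\sum_xf(x)+O(1)$ edges.

The clique can host all parts of $F$ except the one being completed. So (F1) restores the blocks, and then (F2) restores the links. Now every block of $\Gamma(X)$ is the centre of a pattern. Also, any $r$ vertices of the clique lie in a copy of $\Gamma(X')$ inside the clique, where $X'$ is a configuration with one point. Hence (F3), applied to the disjoint union of $X$ and $X'$, infects every remaining edge.

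Letting $X$ consist of many copies of a nearly optimal configuration, we obtain
\[\liminf_{n\to\infty}\frac{\wsat(n,F)}n\le\frac{\kappa+\alpha}{ks}.\]
We next show that $\wsat(n,F)\ge(\kappa+\alpha)n/(ks)$ for all $n\ge ks$. Together with the results of \cite{Tuza,ST} quoted above, the two bounds give $\spr(F)=2$ and the claimed value of $w_F$.

\subsection{The lower bound}
Let $G_0\subset K_n^r$ percolate, and call its edges \emph{initial}. Add the other edges one at a time, so that $G_j=G_{j-1}\cup\{e_j\}$ contains a copy of $F$ through $e_j$. Then $e_j$ is of one of three kinds:
\begin{enumerate}[(1)]
\item an edge of a block of $G_j$;
\item an edge of a link present in $G_j$;
\item an $r$-set each of whose vertices lies in the centre of a copy of a pattern in $G_{j-1}$.
\end{enumerate}
In all cases, every vertex of $e_j$ lies in a block of $G_j$.

List all blocks of $K_n^r$ in order of appearance, breaking ties arbitrarily. A vertex is \emph{new} in the first block containing it and \emph{old} in later ones. A block \emph{owns} those of its initial edges that contain one of its new vertices. No edge has two owners. By the last remark, a block owns all but at most one of its edges that contain a new vertex.

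A class of a block is \emph{rich} if more than $3k/4$ of its vertices are new in that block. It is \emph{poor} if it contains a new vertex but is not rich. Note that an $r$-set contains at most two rich classes. A block is \emph{full} if all its classes are rich.

The \emph{load} of a new vertex $u$ of a full block is the number of initial edges that contain $u$ but not its class. We call $u$ \emph{safe} if its load is less than $b$. (For graphs, there are no poor classes and all loads are zero.) A full block $A$ is \emph{clean} if each of its classes contains a safe vertex and at most $D$ initial edges are foreign to $A$. Let $j(A)$ be the first time at which $A$ is the centre of a copy of a pattern.

\begin{lemma}\label{lem:clean}
Let $A$ be clean. Then $j(A)$ is finite, and the following hold for all $j\le j(A)$ and all safe vertices $u$ of $A$.
\begin{enumerate}[(i)]
\item No block of $G_j$ other than $A$ contains $u$.
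\item Each non-initial edge of $G_j$ containing $u$ is an edge of $A$, or was added as an edge of a link at the port of $A$ containing the class of $u$.
\item At most $2D$ edges of $G_j$ are foreign to $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $j$. Statements (ii) and (iii) hold for $G_0$, and we set $G_{-1}=G_0$. Assume that (ii) and (iii) hold for $G_{j-1}$.

Let a block $B$ of $G_j$ contain $u$, and let $U$ and $W$ be the classes of $u$ in $A$ and $B$. Suppose that $W\ne U$. At least $2b$ edges of $B$ contain $W$, and at most one of them contains $U$. So at least $2b-2$ edges of $G_{j-1}$ contain $u$ but not $U$. They are initial by (ii), which contradicts the safety of $u$. Thus $W=U$. At most $2D+1<t$ edges of $G_j$ are foreign to $A$, so \eqref{eq:rigid} gives $B=A$. This proves (i). If $u\in e_j$, then kind (3) is excluded by (i), because $j-1<j(A)$. Applying (i) to the other two kinds gives (ii).

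Call a set of the form $\{U\cup W:U\in P\}$ a \emph{star}, where $P$ is a port of $A$ and $W$ is a $k$-set disjoint from the classes in $P$. By (ii), each non-initial foreign edge lies in a star, and completes every such star when it is added. The other $a-1$ edges of the star are therefore initial. An edge lies in at most two stars, so there are at most $2D/(a-1)\le D$ non-initial foreign edges. This proves (iii). Since (iii) fails for $K_n^r$, the time $j(A)$ is finite.
\end{proof}

Let $P$ be a port of a clean block $A$, and let $j(P)\le j(A)$ be the first time at which a link at $P$ is present. Fix one such link, the \emph{first link} at $P$. Let $Z(P)$ be the set of classes on its other side, and let $L(P)$ be the set of its initial edges.

\begin{lemma}\label{lem:link}
We have $|L(P)|\ge a^2-1$, and no edge of $L(P)$ has an owner. If $P=P_i(A)$ and $P'$ are distinct ports of clean blocks $A$ and $A'$ with $L(P)\cap L(P')\neq\emptyset$, then $Z(P)=P'=P_{-i}(A')$ and $Z(P')=P$.
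\end{lemma}
\begin{proof}
By Lemma~\ref{lem:clean}(ii) and the minimality of $j(P)$, the only possible non-initial edge of the first link is $e_{j(P)}$. All vertices of an edge in $L(P)$ lie in blocks of $G_{j(P)}$, so an owner of this edge would appear by time $j(P)$. It would contain a safe vertex of $A$, and so it would equal $A$. This is impossible, since the edge is foreign to $A$.

For the last claim, we may assume by symmetry that $j(P)\le j(P')$. A common edge has the form $U\cup W$ with $U\in P$ and $W\in Z(P)$, and it contains a class $U'\in P'$, where $U'\neq U$. A safe vertex of $U'$ lies in a block of the first link at $P$. Since $j(P)\le j(A')$, this block is $A'$. Hence $W=U'$ and $Z(P)=P_{-i}(A')=P'$. In particular $j(P')=j(P)$, and the same argument gives $Z(P')=P$.
\end{proof}

In the situation of the lemma, we call $P$ and $P'$ \emph{partners}. An initial edge is \emph{regular} if it is the union of two rich classes of its owner, or if it lies in $L(P)$ for a port $P$ with a partner. In both cases it is a union of two rich classes, so it contains no other rich class. Each rich class lies in at most $3b$ regular edges.

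A full block is \emph{faulty} if it is not clean, or if at least $a-1$ irregular initial edges contain one of its classes. We use the following notation:
\begin{itemize}
\item $N$ is the number of full blocks, $N_1$ the number of those that are not clean, and $N_2$ the number of faulty ones;
\item $I$ is the number of irregular initial edges;
\item $\omega$ is the number of pairs consisting of a rich class and an old vertex in it.
\end{itemize}

\begin{lemma}\label{lem:few}
We have $da^2N_1+CQN_2\le I/50+b\omega/k$.
\end{lemma}
\begin{proof}
If a full block is not clean, then all initial edges foreign to it are irregular. So at most $2I/D$ full blocks have more than $D$ such edges. Next, a regular edge adds to the load of $u$ only if $u$ is old in one of the two classes of that edge. The loads therefore sum to at most $2kI+3b\omega$. A class of a full block with no safe vertex has total load at least $3kb/4$. Hence
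\[N_1\le \frac{2I}D+\frac{3I}b+\frac{4\omega}k,\qquad N_2\le N_1+\frac{2I}{a-1}.\]
The claim follows from the choice of $a$ and $D$, since $b$ is large.
\end{proof}

\begin{lemma}\label{lem:cost}
The costs of the full blocks sum to at least $\alpha N-CQN_2$.
\end{lemma}
\begin{proof}
Let $P$ be a port of a non-faulty block $A$. It has a partner, since otherwise all of $L(P)$ would be irregular. Moreover, every link at $P$ that is present by time $j(A)$ has $Z(P)$ as its other side. Indeed, a class outside $Z(P)$ would give a star with at least $a-1$ initial edges, all of them irregular.

Assume that $N>0$, and let $X$ be the set of full blocks, with their labels. Put $\pi_iA=A'$ when $P_i(A)$ and $P_{-i}(A')$ are partners, and extend these partial injections to permutations of $X$. We show that $f(A)=c(A)$ whenever the ball $\mathcal B$ of radius $R$ around $A$ contains no faulty block. This suffices, because at most $QN_2$ blocks are excluded and $\sum_{A\in X}f(A)\ge\alpha N$.

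Choose $A_0\in\mathcal B$ with $j=j(A_0)$ minimal. In $G_j$, the block $A_0$ is the centre of a copy of the pattern of a point $x^*$ in some configuration. Let $\psi(z)$ be the block of this copy corresponding to a point $z$. Suppose that $z$ is at distance less than $2R$ from $x^*$, and that $\psi(z)$ and $\pi_i\psi(z)$ both lie in $\mathcal B$. By the first paragraph and the minimality of $j$, the blocks $\psi(\pi_iz)$ and $\pi_i\psi(z)$ share the classes of a port. By Lemma~\ref{lem:clean}(i), they are equal.

Following a shortest path from $A_0$ to $A$, we thus find $z$ within distance $R$ of $x^*$ with $\psi(z)=A$. Continuing, we get $\psi(uz)=uA$ for every word $u$ of length at most $R$. As $\psi$ is injective and preserves labels, $z$ and $A$ have the same $R$-view. Therefore $f(A)=f(z)=c(A)$.
\end{proof}

We can now count the initial edges. Give each of them weight 1, and set aside $1/50$ of the weight of every irregular edge. An owned edge gives its remaining weight to its owner, and an edge of $L(P)$ gives $1/2$ to $P$. By Lemma~\ref{lem:link}, no edge gives more than it has. A full block $A$ receives at least $h+c(A)$, and the ports of a clean block receive at least $d(a^2-1)$ in total.

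Consider a block that has a new vertex but is not full. Let $S$ be the set of its rich and poor classes. Suppose that $p$ of them are poor and that $S$ consists of $J$ arcs, so that $p+J\ge1$. The irregular edges owned by the block either leave $S$ or contain a poor class. By Lemma~\ref{lem:H}(i), the block receives at least
\[\lambda|S|-K-J-1+\Bigl(\frac12-\frac1{50}\Bigr)\frac{bJ}5-\frac{2b+2}{50}\,p\ \ge\ \lambda\Bigl(|S|-\frac p4\Bigr),\]
where we used that $\lambda\ge b$ and that $b$ is large.

Let $n'$ be the sum of $|S|-p/4$ over these blocks. Every vertex is new in exactly one block, so $k(sN+n')\ge n+\omega$. Lemmas~\ref{lem:cost} and~\ref{lem:few}, together with $\lambda\ge(\kappa+\alpha)/s\ge b$, now yield
\[|G_0|\ge(\kappa+\alpha)N+\lambda n'+\frac I{50}-da^2N_1-CQN_2\ge\frac{\kappa+\alpha}{s}\cdot\frac{n+\omega}k-\frac{b\omega}k\ge\frac{\kappa+\alpha}{ks}\,n.\]
This completes the proof of Proposition~\ref{prop:blocks}.\qed

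\section{Prescribing the value---proof of Proposition~\ref{prop:value}}\label{sec:value}
In this section we assume Proposition~\ref{prop:tests}. Let $A=\ell^c$, where the integer $c$ is chosen below, and let $\beta=Ay\in[0,1]$. We take $\ell$ so large that $A\le2^\ell$. The polynomials below then do not depend on $c$.

For a binary string $u$, write $[u]=\sum_iu_i2^{-i}$, and call $u$ \emph{true} if $[u]<\beta$. From $u$ one can efficiently build a machine of description length $O(\ell+|u|)$ that halts exactly when $u$ is true. Let $\cT_u$ be its test. Let $I_u$ be the string listing the words of $\cT_u$, each written in the order in which its letters are applied and followed by a symbol $\#$. For a suitable absolute integer $c'$, put $\nu(u)=c'\lceil\log_2(\ell+|u|)\rceil$. Then
\begin{equation}\label{eq:gap}
\text{if $u$ is false, a proportion at least $|I_u|2^{-\nu(u)}$ of the points of any action fail $\cT_u$.}
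\end{equation}

\subsection{The local problem}
The intended structure is a forest. Its nodes have \emph{names} $\sC_u$, for binary strings $u$, and $\sD_{u,i}$, for non-empty $u$ and $0\le i\le\nu(u)$. The name of a node prescribes the names of its children.
\begin{itemize}
\item A node $\sC_\emptyset$ has no children and is called a \emph{leaf}.
\item A node $\sC_{u0}$ has two children $\sC_u$.
\item A node $\sC_{u1}$ has two children $\sC_u$ and a third child $\sD_{u1,\nu(u1)}$.
\item A node $\sD_{u,i}$ with $i\ge1$ has two children $\sD_{u,i-1}$.
\item A node $\sD_{u,0}$ has no children and is called a \emph{tester}.
\end{itemize}
We encode names as strings over a fixed alphabet, terminated by an end marker. Leaves and testers use their own reserved symbols, and the name $\sD_{u,0}$ begins with $I_u$.

A \emph{record} is a string with five tracks, numbered 0 to 4 and padded with blanks. Track 0 holds a name, and tracks 1 to 3 hold the names of the prescribed children. For the name $\sD_{u,0}$, track 4 holds one bit under each $\#$, and these bits must form a vector accepted by $\cT_u$. There is a one-tape Turing machine with $O(\ell)$ states that accepts only records. We may assume that it accepts every suitably padded record of $\sC_u$ or $\sD_{u,i}$ in time $\poly(\ell+|u|)$.

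Each node will be represented by a rectangular computation table of this machine. We use nine partial injections $\se,\sn,\sP_1,\sP_2,\sP_3,\sq_1,\sq_2,\sq_3,\rho$ and a permutation $\zeta$, where $\se$ and $\sn$ stand for east and north. A partial injection is encoded by a permutation extending it and a label bit marking its domain. The label of a point also holds an entry of a computation table and a \emph{counter} in $\Z_A$. Thus $d=10$, and there are $O(\ell A)\le\ell^{2c}$ labels.

A point is \emph{idle} if none of $\se^{\pm1},\sn^{\pm1}$ is defined at it. A \emph{bottom point} is a non-idle point at which $\sn^{-1}$ is undefined. A \emph{head} is a bottom point at which $\se^{-1}$ is undefined. The name of a head $x$ is read on track 0 at $x,\se x,\se^2x,\dots$, up to the first end marker, if there is one. We impose the following constraints at each point $z$. An equation includes the requirement that both sides are defined.
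\begin{enumerate}[(C1)]
\item If $\se z$ is defined, then each of $\sn,\sn^{-1}$ is defined at $z$ exactly when it is defined at $\se z$. The same holds with $\se$ and $\sn$ exchanged. If $\se z$ and $\sn z$ are defined, then $\se\sn z=\sn\se z$.
\item If $z$ is not idle, then the labels near $z$ obey the usual local rules for the table of an accepting run whose tape is the bottom row.
\item Suppose that $z$ is a bottom point with a non-blank symbol on track $i\in\{1,2,3\}$. Then $\sP_iz$ carries this symbol on track 0, and $\sP_i\se z=\se\sP_iz$ unless the symbol is an end marker. If $z$ is a head, then $\sP_iz$ is a head at which $\sP_j^{-1}$ is undefined for all $j\ne i$.
\item Suppose that $z$ is a bottom point with a tester symbol on track 0. For each $g\in\{\sq_1^{\pm1},\sq_2^{\pm1},\sq_3^{\pm1}\}$, the point $gz$ carries the same symbol on track 0, and it is a head if $z$ is. Moreover, $g\se z=\se gz$ unless the symbol is an end marker.
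\item Suppose that $z$ is a bottom point whose symbol on track 0 is a letter of a word or $\#$. If $z$ is a head or follows a $\#$, then $\rho z=z$. If the symbol is a letter $g$, read as one of the maps $\sq_i^{\pm1}$, then $\rho\se z=\se g\rho z$. If it is $\#$, then the bit on track 4 records whether $\rho z=z$.
\item The counter of $\zeta z$ exceeds that of $z$ by one. If $z$ is a head with a leaf symbol on track 0, then its counter is 0.
\end{enumerate}
A point violating a constraint is an \emph{error}. A head with a non-blank symbol on track 3 is \emph{rewarded}. We set
\[f(z)=1+4\cdot\mathbf 1_{z\text{ is an error}}-\mathbf 1_{z\text{ is rewarded}}.\]
This defines a local problem with $C=5$ and an absolute radius $R$.

\subsection{The value is at most $1-y$}
If $\beta=0$, a configuration of idle points will do. Otherwise, let $u^{(j)}$ consist of the first $j$ digits of the binary expansion of $\beta$ that has infinitely many ones. All these strings are true.

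Fix $J$ and a sufficiently divisible integer $N$. For $0\le j\le J$ and $u=u^{(j)}$, take $N2^{-j}$ nodes $\sC_u$. If $u$ ends in 1, also take $N2^{\nu(u)-i-j}$ nodes $\sD_{u,i}$ for each $i$. These nodes can be arranged in a forest as prescribed. Let the generators of $\cT_u$ act on the testers $\sD_{u,0}$ by disjoint copies of a perfect action.

Replace each node by an accepting table for its record. Let the maps $\sP_i$ and $\sq_i$ carry the relevant bottom points to the same positions in the $i$-th child and in the image under the $i$-th generator, respectively. At each position of $I_u$, let $\rho$ act on the testers by the part of the current word that precedes this position. All these maps are injective, and (C1)--(C5) hold.

The number of points used is at most $N\sum_j2^{-j}\poly(\ell+j)$. This is at most $AN$ once $c$ is a large enough absolute constant. Add idle points to reach $AN$ points. Let $\zeta$ be a cycle through all points in which every $A$-th point is the head of a leaf, and set the counters accordingly. There are no errors and $N[u^{(J)}]$ rewards, so the average cost is $1-[u^{(J)}]/A$. This tends to $1-y$ as $J\to\infty$.

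\subsection{The value is at least $1-y$}
Consider any configuration $X$, with $E$ errors. The \emph{row} of a head $x$ is the longest sequence $x,\se x,\se^2x,\dots$ of bottom points. Its \emph{box} consists of all points $\sn^iz$ with $i\ge0$ and $z$ in the row. Distinct heads have disjoint boxes, since one recovers the head by applying $\sn^{-1}$, and then $\se^{-1}$, as long as possible.

Call a head \emph{sound} if its box contains no error. At most $E$ heads are unsound. By (C1) and (C2), the box of a sound head is a rectangle whose row spells a record. By (C3), its children $\sP_ix$ are heads with the prescribed names, and no head occurs twice as a child of sound heads.

\begin{lemma}\label{lem:false}
Let $u$ be false. Let $Y_u$ be the set of heads named $\sD_{u,0}$, and suppose that $E_u$ of them are unsound. Then $|Y_u|\le2^{\nu(u)}E_u$.
\end{lemma}
\begin{proof}
By (C4), the maps $\sq_i^{\pm1}$ send the sound heads of $Y_u$ into $Y_u$. Restrict each $\sq_i$ to a partial injection of $Y_u$, and extend it to a permutation. This gives an action on $Y_u$.

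The words of $\cT_u$ have $|I_u|$ initial segments in total, including the empty ones, and each acts as a permutation. So for all but $|I_u|E_u$ heads $x\in Y_u$, the trajectories of $x$ along these words contain only sound heads. For such $x$, induction using (C4) and (C5) gives $\rho\se^jx=\se^jwx$, where $w$ is the part of the current word that precedes position $j$. Hence the bits in the record of $x$ tell correctly which words fix $x$, and so $x$ passes $\cT_u$. The lemma now follows from \eqref{eq:gap}.
\end{proof}

We assign to each name a potential $\phi\in[0,1]$. Let $\phi(\sC_u)$ be the point of $[0,1]$ nearest to $2^{|u|}(\beta-[u])$. Let $\phi(\sD_{u,i})$ be 0 if $u$ is true, and $2^{i-\nu(u)}$ otherwise. For every sound head $x$ with children,
\begin{equation}\label{eq:pot}
\mathbf 1_{x\text{ is rewarded}}+\phi(x)\le\sum_{z\text{ child of }x}\phi(z).
\end{equation}
This is clear for the names $\sD_{u,i}$ and $\sC_{u0}$. For $\sC_{u1}$, put $\xi=2^{|u|}(\beta-[u])$. If $u1$ is true, then $\xi>1/2$ and both sides equal $\min(2\xi,2)$. If $u1$ is false, then the left side is 1, and so is the potential of the third child.

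Summing \eqref{eq:pot}, we see that the number of sound rewarded heads is at most $E$ plus the total potential of the sound leaves and testers. By Lemma~\ref{lem:false}, the testers contribute at most $\sum_uE_u\le E$. Cutting the cycles of $\zeta$ at the errors shows that at most $|X|/A+E$ points have counter 0. So the leaves contribute at most $\beta(|X|/A+E)\le y|X|+E$. Counting the unsound heads as well, there are at most $y|X|+4E$ rewards. The total cost is therefore at least $(1-y)|X|$, which completes the proof of Proposition~\ref{prop:value}.\qed

\section{Tests with a polynomial gap---proof of Proposition~\ref{prop:tests}}\label{sec:tests}
The reduction from games to tests in \cite{BCLV} uses separate generators for each question, and its loss is exponential in the answer length. We instead spread the questions over the points of the action, and check their consistency by sorting them.

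\subsection{Tailored games}
We use tailored games in the following form, obtained by padding all data to a common length $m$. Put $K=2^m$. Each $p\in\{0,\dots,K-1\}$ determines a \emph{question} $v(p)\in\{0,1\}^m$. The referee chooses an even $p$ uniformly and asks the questions $v(p)$ and $v(p+1)$. Each is answered by a vector in $\mathbb F_2^m$. Some coordinates of an answer, depending only on its question, are \emph{readable}. The two questions and the readable coordinates of the two answers determine a list of $m$ affine equations in the joint answer $\gamma\in\mathbb F_2^{2m}$. The referee accepts if all of them hold.

Let $\tr$ be the normalised trace, and let $\|Z\|^2=\tr(Z^*Z)$. A \emph{strategy} assigns to each question $v$ orthogonal projections $(P^v_a)_{a\in\mathbb F_2^m}$ that sum to the identity, all on one finite-dimensional space. It answers the questions $(v,w)$ by $(a,b)$ with probability $\tr(P_a^vP_b^w)=\|P_b^wP^v_a\|^2$.

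A \emph{signed permutation} of a finite set $\Omega$ is a matrix that permutes the basis $\Omega$ of $\mathbb C^\Omega$ up to signs. Given matrices $X_1,X_2,\dots$ and a 0--1 vector $I$, we write $X^I$ for the product of those $X_i$ with $I_i=1$, where smaller indices act first.

\begin{theorem}[Bowen, Chapman and Vidick \cite{BCV}; see also {\cite[Theorem 7.4]{BCLV}}]\label{thm:BCV}
From a Turing machine $M$ one can compute in polynomial time a tailored game with $m\le\poly(|M|)$. Its questions, readable coordinates and equations are computed in time $\poly(|M|)$, and it has the following properties.
\begin{enumerate}[(i)]
\item If $M$ halts, then there are signed permutations $X_{v,i}$ of a finite set $\Omega$, for all questions $v$ and $1\le i\le m$, as follows. They square to the identity, and the readable ones are diagonal. For each pair of questions that is asked, the corresponding $2m$ matrices commute. The strategy $P^v_a=\prod_i\frac12(1+(-1)^{a_i}X_{v,i})$ wins with probability 1.
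\item If $M$ does not halt, then every strategy wins with probability at most $1/2$.
\end{enumerate}
\end{theorem}

Suppose that we are given signed permutations $X_{v,i}$ that square to the identity, the readable ones being diagonal. For even $p$, let $X_1,\dots,X_{2m}$ be those of $v(p)$ followed by those of $v(p+1)$. At a basis vector $x$, the diagonal entries $(-1)^{\gamma_i}$ of the readable matrices determine a list of equations. We call $x$ \emph{correct for $p$} if $X_iX_jx=X_jX_ix$ for all $i,j$, and
\[X^Ix=(-1)^{\gamma_0}x\qquad\text{for every equation $I\cdot\gamma=\gamma_0$ in this list.}\]
In case (i) of the theorem, every $x$ is correct for every even $p$. Indeed, $x$ is a sum of joint eigenvectors whose answers have the given readable coordinates, and all these answers are accepted.

\subsection{The test}
We first allow polynomially many generators, and we let the points carry labels of polynomially many bits. A label bit can be replaced by a new generator, the bit being 1 at the points that this generator moves. Conversely, a labelled action on $Y$ gives an unlabelled one on $Y\times\Z_2$: the old generators act on $Y$, and the new generator adds the bit to the second coordinate.

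By a theorem of Bene\v s \cite{Ben}, there is a fixed, explicit sequence $j_1,\dots,j_{2m-1}$ of coordinates of $\{0,1\}^m$ with the following property. Every permutation of $\{0,1\}^m$ is a composition of $2m-1$ stages, where stage $l$ swaps some pairs that differ only in coordinate $j_l$. We identify $\{0,1\}^m$ with $\{0,\dots,K-1\}$ and with $\Z_K$, and we put $j_0=0$, the units digit.

The generators are
\[t_j\ \ (0\le j<m),\qquad g_{l,i}\ \ (0\le l\le2m,\ 1\le i\le m),\qquad h_{e,i}\ \ (1\le e\le m,\ 0\le i\le 2m).\]
The label of a point $y$ consists of a \emph{position} $p(y)\in\Z_K$, questions $v_l(y)$ and signs $\varepsilon_{l,i}(y)$. Let $\tilde g_{l,i}$ be the signed permutation $y\mapsto\varepsilon_{l,i}(y)g_{l,i}y$. For a word $w$, define the \emph{packet}
\[\Pi_l(y,w)=\bigl(v_l(wy);\ w^{-1}\tilde g_{l,1}wy,\dots,w^{-1}\tilde g_{l,m}wy\bigr),\]
which consists of a question and $m$ signed points. We refer to $l$ as its \emph{layer}. Write $\Pi\preceq\Pi'$ if $\Pi=\Pi'$ or the question of $\Pi$ is lexicographically smaller than that of $\Pi'$. This relation is transitive.

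A point $y$ with position $p$ passes if the following hold.
\begin{enumerate}[(T1)]
\item For all $i,j$ we have $t_it_jy=t_jt_iy$, $t_j^2y=t_{j+1}y$ and $p(t_jy)=p+2^j$, where $t_m=1$.
\item If $l<2m$ and digit $j=j_l$ of $p$ is 0, then $\{\Pi_l(y,1),\Pi_l(y,t_j)\}=\{\Pi_{l+1}(y,1),\Pi_{l+1}(y,t_j)\}$ as multisets.
\item If $p+2^j<K$, then $\Pi_{2m}(y,1)\preceq\Pi_{2m}(y,t_j)$.
\item If $p$ is even, then $v_0(y)=v(p)$ and $v_1(y)=v(p+1)$. Moreover, renaming the generators of layers 0 and 1 as $g_1,\dots,g_{2m}$, we have
\[p(g_iy)=p,\qquad\tilde g_i^2y=y,\qquad\tilde g_i\tilde g_jy=\tilde g_j\tilde g_iy,\qquad g_iy=y\ \text{ for readable }i.\]
\item If $p$ is even, let $I\cdot\gamma=\gamma_0$ be the $e$-th equation determined by the readable signs at $y$. Then $h_{e,0}y=h_{e,2m}y=y$ and $h_{e,i}y=g_i^{I_i}h_{e,i-1}y$ for all $i\ge1$. Moreover, the signs $\varepsilon_i(h_{e,i-1}y)$ with $I_i=1$ have product $(-1)^{\gamma_0}$.
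\end{enumerate}
Note that (T5) implies $\tilde g^Iy=(-1)^{\gamma_0}y$. All conditions involve only words of bounded length and can be checked in polynomial time.

Suppose that $M$ halts. In layer 0, place the question $v(p)$ at position $p$. Obtain layer 1 by swapping positions $p$ and $p+1$ for all even $p$. Obtain the later layers by Bene\v s stages, so that layer $2m$ is sorted. On $\Omega\times\Z_K$, let $t_j$ add $2^j$ to the position. Let $\tilde g_{l,i}$ act on $\Omega\times\{p\}$ as $X_{v,i}$, where $v$ is the question at position $p$ in layer $l$. Then (T1)--(T4) hold.

For even $p$, commutation implies that the readable signs, and hence the equations, are constant on each orbit of $g_1,\dots,g_{2m}$. So the recursion in (T5) defines permutations $h_{e,i}$ of $\Omega\times\{p\}$. We let them act trivially at odd positions. Since all points of $\Omega$ are correct, (T5) holds too, and the action is perfect.

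\subsection{From an action to signed permutations}
We need the following fact about nearly sorted sequences.

\begin{lemma}\label{lem:sort}
Let $\Pi_0,\dots,\Pi_{K-1}$ be packets, and let $B$ be a set of indices. Suppose that $\Pi_p\preceq\Pi_{p+2^j}$ whenever $p\notin B$ and $p+2^j<K$. Then, after deleting at most $8m^2|B|$ indices, any two remaining packets with the same question are equal.
\end{lemma}
\begin{proof}
For $0\le p\le p+q<K$, walk from $p$ to $p+q$ by adding the powers of two in the binary expansion of $q$, in increasing order. Call $(p,q)$ \emph{broken} if some step starts in $B$. For each $q$, at most $m|B|$ pairs are broken.

Delete $p$ if, for some $1\le j\le m$, at least $2^j/4$ of the pairs $(p,q)$ with $q<2^j$ are broken, or at least $2^j/4$ of the pairs $(p-q,q)$ with $q<2^j$ are broken. This deletes at most $8m^2|B|$ indices. Given remaining indices $p<p'$, choose $j$ with $2^{j-1}\le p'-p<2^j$. There are more than $2^{j-1}$ values $q\in[0,p'-p]$. For one of them, neither $(p,q)$ nor $(p+q,p'-p-q)$ is broken. Thus $\Pi_p\preceq\Pi_{p'}$, which proves the lemma.
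\end{proof}

\begin{lemma}\label{lem:decode}
Suppose that a proportion $\eta$ of the points fail in an action on $Y$. Then there are signed permutations $X_{v,i}$ of $Y$ that square to the identity, the readable ones being diagonal, with the following property. A uniform $x\in Y$ is correct for an independent uniform even $p$ with probability at least $1-\poly(m)\eta$.
\end{lemma}
\begin{proof}
For $c\in\Z_K$, let $t^c$ be the ordered product of the $t_j$ over the non-zero binary digits of $c$. Call $(x,c)$ \emph{good} if $t^cx$ passes, has position $p(x)+c$, and
\begin{equation}\label{eq:flat}
\Pi_l(x,t^{c+2^j})=\Pi_l(x,t_jt^c)\qquad\text{for all }l,j.
\end{equation}
The word $t_jt^c$ can be turned into $t^{c+2^j}$ by $O(m^2)$ uses of the relations in (T1). So these two words agree on all but a proportion $O(m^2\eta)$ of the points. Equation \eqref{eq:flat} holds if they agree at $x$ and at the points $(t_jt^c)^{-1}g_{l,i}t_jt^cx$. Since every word acts as a permutation, for each $c$ all but a proportion $\poly(m)\eta$ of the pairs $(x,c)$ are good.

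Fix $x$. For each layer $l$, form an array whose entry at position $p(x)+c$ is $\Pi_l(x,t^c)$. Let $B_x$ be the set of positions for which $(x,c)$ is not good. For $y=t^cx$, the packets $\Pi_l(x,t^c)$ and $\Pi_l(x,t_jt^c)$ are obtained from $\Pi_l(y,1)$ and $\Pi_l(y,t_j)$ by applying $(t^c)^{-1}$ to all their points. So, by \eqref{eq:flat}, conditions (T2) and (T3) carry over to the arrays at all positions outside $B_x$.

In particular, the multisets of entries of two consecutive layers differ in at most $2|B_x|$ elements, and Lemma~\ref{lem:sort} applies to the last layer. We obtain a packet $\Phi_x(v)$ for each question $v$, with the following property. In every layer, all but $(8m^2+4m)|B_x|$ entries equal $\Phi_x$ of their own question.

Call $(x,c)$ \emph{very good} if it is good and its entries in layers 0 and 1 agree with $\Phi_x$ in this sense. Call it \emph{excellent} if $((t^c)^{-1}wt^cx,c)$ is very good for every word $w$ of length at most 2. All but a proportion $\poly(m)\eta$ of the pairs $(x,c)$ are excellent.

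Tentatively, let $X_{v,i}x$ be the $i$-th signed point of $\Phi_x(v)$, say $\varepsilon x'$. Keep this value if the tentative value at $x'$ is $\varepsilon x$ and, when $i$ is readable, $x'=x$. Otherwise, set $X_{v,i}x=x$. This defines signed permutations that square to the identity, and the readable ones are diagonal.

Let $(x,c)$ be excellent with $p=p(x)+c$ even, and put $y=t^cx$. The points $y$, $g_iy$ and $h_{e,i}y$ pass the test, as do their images under each $g_j$. By (T4) and (T5), they all have position $p$, and hence carry the questions $v(p)$ and $v(p+1)$ in layers 0 and 1. It follows that $X_j$ agrees with $(t^c)^{-1}\tilde g_jt^c$ at the preimages under $t^c$ of $y$, $g_iy$ and $h_{e,i}y$. Here (T4) ensures that the tentative values were kept. Conditions (T4) and (T5) at $y$ now say that $x$ is correct for $p$. Finally, $(x,p(x)+c)$ is uniform when $(x,c)$ is, and conditioning on an even position costs a factor of 2.
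\end{proof}

\subsection{From signed permutations to a strategy}
We use the following theorem of de la Salle \cite{dlS}. If positive semidefinite matrices $A_a$ sum to the identity and $\sum_a\|A_a\|^2>1-\xi$, then there are orthogonal projections $P_a$ that sum to the identity and satisfy $\sum_a\|A_a-P_a\|^2<9\xi$.

\begin{lemma}\label{lem:round}
Let $X_{v,i}$ be signed permutations of $Y$ that square to the identity, the readable ones being diagonal. Let $\delta_p$ be the proportion of points that are not correct for $p$. Then there is a strategy that, for each even $p$, loses with probability at most $\poly(m)\sqrt{\delta_p}$.
\end{lemma}
\begin{proof}
Let $Q^v_a$ be the product of the projections $\frac12(1+(-1)^{a_i}X_{v,i})$, where smaller indices act first. Summing over one coordinate at a time gives $\sum_a(Q^v_a)^*Q^v_a=\sum_aQ^v_a(Q^v_a)^*=1$. For each $v$, choose projections $P^v_a$ summing to the identity that minimise $\sum_a\|P_a^v-Q_a^v\|^2$. This is our strategy.

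Fix $p$, with questions $v,w$ and matrices $X_1,\dots,X_{2m}$, and write $\delta=\delta_p$. For $\gamma=(a,b)$, put
\[Q_\gamma=Q^w_bQ^v_a=\mathbb E_I(-1)^{I\cdot\gamma}X^I,\qquad \Delta_\gamma=\sum_i\|X_iQ_\gamma-(-1)^{\gamma_i}Q_\gamma\|,\]
where $I$ is uniform in $\mathbb F_2^{2m}$. We have $\|X_iX_j-X_jX_i\|\le2\sqrt\delta$. So, writing $e_i$ for the $i$-th unit vector, Plancherel's identity gives
\[\sum_\gamma\|X_iQ_\gamma-(-1)^{\gamma_i}Q_\gamma\|^2=\mathbb E_I\|X_iX^I-X^{I+e_i}\|^2\le16m^2\delta.\]
Hence $\sum_\gamma\Delta_\gamma^2\le\poly(m)\delta$.

The same bound holds for the analogous quantities $\Delta_a$ defined from the single question $v$. Put $A_a=(Q_a^v)^*Q_a^v$. Applying the factors of $(Q_a^v)^*$ one at a time shows that $\|A_a-Q_a^v\|\le\Delta_a/2$. Since $\sum_a\|Q_a^v\|^2=1$, we get $\sum_a\|A_a\|^2\ge1-\poly(m)\sqrt\delta$. De la Salle's theorem therefore gives
\begin{equation}\label{eq:PQ}
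\sum_a\|P_a^v-Q_a^v\|^2\le\poly(m)\sqrt\delta,
\end{equation}
and likewise for $w$.

Now let $\gamma$ be rejected, so that it violates an equation $I\cdot\gamma=\gamma_0$ of its own list. Let $E$ be the diagonal projection onto the points that are correct for $p$. Let $R_\gamma$ be the diagonal projection onto the points whose readable signs agree with $\gamma$. By the definition of $\Delta_\gamma$,
\[\|(1-R_\gamma)Q_\gamma\|\le\Delta_\gamma/2,\qquad\|X^IQ_\gamma+(-1)^{\gamma_0}Q_\gamma\|\le\Delta_\gamma.\]
Correctness gives $ER_\gamma X^I=(-1)^{\gamma_0}ER_\gamma$. So the second inequality implies $\|ER_\gamma Q_\gamma\|\le\Delta_\gamma/2$. Consequently, $\|Q_\gamma\|\le\|(1-E)Q_\gamma\|+\Delta_\gamma$. Since $\sum_\gamma\|(1-E)Q_\gamma\|^2=\tr(1-E)=\delta$, we obtain
\begin{equation}\label{eq:rej}
\sum_{\gamma\text{ rejected}}\|Q_\gamma\|^2\le\poly(m)\delta.
\end{equation}

Finally, $P_b^wP_a^v-Q_b^wQ_a^v=P_b^w(P_a^v-Q_a^v)+(P_b^w-Q_b^w)Q_a^v$, and so
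\[\sum_{a,b}\|P_b^wP_a^v-Q_b^wQ_a^v\|^2\le2\sum_a\|P_a^v-Q_a^v\|^2+2\sum_b\|P_b^w-Q_b^w\|^2.\]
The losing probability is the sum of $\|P_b^wP_a^v\|^2$ over the rejected answers. The lemma thus follows from \eqref{eq:PQ} and \eqref{eq:rej}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tests}]
By Lemmas~\ref{lem:decode} and~\ref{lem:round} and Jensen's inequality, an action in which a proportion $\eta$ of the points fail yields a strategy that loses with probability at most $\poly(m)\sqrt\eta$. If $M$ does not halt, Theorem~\ref{thm:BCV} forces $\eta\ge\eta_0$ for some $\eta_0=1/\poly(|M|)$. So our test satisfies (i)--(iii), and it remains to reduce the number of generators.

After removing the labels, let the test have generators $\sigma_0,\dots,\sigma_{q-1}$ and words of total length $L$. The new test has two generators $\theta,\sigma$ and one label bit, which \emph{marks} some points and is encoded by a third generator. We read $\sigma_i$ as $\theta^{-i}\sigma\theta^i$. A point $y$ passes if both of the following hold:
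\begin{itemize}
\item one of $y,\theta y,\dots,\theta^{q-1}y$ is marked;
\item if $y$ is marked, then so are all the points $\sigma_i^{\pm1}y$, and $y$ passes the old test.
\end{itemize}
A perfect action of the old test on $Y$ gives one of the new test on $Y\times\Z_q$. Namely, let $\theta$ add 1 to the second coordinate, let $\sigma$ act on $Y\times\{i\}$ as $\sigma_i$, and mark $Y\times\{0\}$.

Conversely, suppose that $M$ does not halt. Consider an action of the new test on $Y'$, with $E$ failing points and marked set $Y$. Then $|Y'|\le E+q|Y|$. Restrict each $\sigma_i$ to a partial injection of $Y$, and extend it to a permutation of $Y$. A point of $Y$ passes the old test if it passes the new one and its trajectories along the words avoid the failing points. Hence $\eta_0|Y|\le(L+1)E$, and therefore $|Y'|\le\poly(|M|)E$, as required.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AI} D. Aharonov and S. Irani, \emph{Hamiltonian complexity in the thermodynamic limit}, Proc. STOC (2022).
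\bibitem{Alon} N. Alon, \emph{An extremal problem for sets with applications to graph theory}, J. Combin. Theory Ser. A \textbf{40} (1985), 82--89.
\bibitem{AH} R. Ascoli and X. He, \emph{Rational values of the weak saturation limit}, arXiv:2501.15686.
\bibitem{Ben} V. E. Bene\v s, \emph{Optimal rearrangeable multistage connecting networks}, Bell System Tech. J. \textbf{43} (1964), 1641--1656.
\bibitem{Bol} B. Bollob\'as, \emph{Weakly $k$-saturated graphs}, Beitr\"age zur Graphentheorie, Teubner, 1968, 25--31.
\bibitem{BCLV} L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, \emph{The Aldous--Lyons conjecture I: Subgroup tests}, arXiv:2408.00110.
\bibitem{BCV} L. Bowen, M. Chapman and T. Vidick, \emph{The Aldous--Lyons conjecture II: Undecidability}, arXiv:2501.00173.
\bibitem{CX} Y. Chen and T. Xie, \emph{The complexity of weak saturation for complete graphs and balanced complete bipartite graphs}, arXiv:2607.04185.
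\bibitem{EKKRV} F. Erg\"un, S. Kannan, S. R. Kumar, R. Rubinfeld and M. Viswanathan, \emph{Spot-checkers}, J. Comput. System Sci. \textbf{60} (2000), 717--751.
\bibitem{EJKL} A. Espuny D\'iaz, B. Janzer, G. Kronenberg and J. Lada, \emph{Long running times for hypergraph bootstrap percolation}, arXiv:2209.02015.
\bibitem{FMS} D. Fabian, P. Morris and T. Szab\'o, \emph{Graph bootstrap percolation---a discovery of slowness}, arXiv:2602.12736.
\bibitem{Frankl} P. Frankl, \emph{An extremal problem for two families of sets}, European J. Combin. \textbf{3} (1982), 125--127.
\bibitem{HL} I. Hartarsky and L. Lichev, \emph{The maximal running time of hypergraph bootstrap percolation}, arXiv:2208.13489.
\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{$\mathsf{MIP}^*=\mathsf{RE}$}, arXiv:2001.04383.
\bibitem{Kalai} G. Kalai, \emph{Hyperconnectivity of graphs}, Graphs Combin. \textbf{1} (1985), 65--79.
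\bibitem{LL} H. Li and X. Liu, \emph{Turing universality, computability, and incompleteness in hypergraph Tur\'an theory}, arXiv:2609.04295.
\bibitem{LNPS} W. Liu, X. Nie, S. Piga and B. Sch\"ulke, \emph{Upper bounds on the running time of bootstrap percolation}, arXiv:2604.22630.
\bibitem{NR} J. A. Noel and A. Ranganathan, \emph{On the running time of hypergraph bootstrap percolation}, arXiv:2206.02940.
\bibitem{PS} A. Polishchuk and D. A. Spielman, \emph{Nearly-linear size holographic proofs}, Proc. STOC (1994).
\bibitem{Rodl} V. R\"odl, \emph{On a packing and covering problem}, European J. Combin. \textbf{6} (1985), 69--78.
\bibitem{dlS} M. de la Salle, \emph{Orthogonalization of positive operator valued measures}, C. R. Math. \textbf{360} (2022), 549--560.
\bibitem{ST} A. Shapira and M. Tyomkyn, \emph{Weakly saturated hypergraphs and a conjecture of Tuza}, arXiv:2111.02373.
\bibitem{Ter} N. Terekhov, \emph{A short proof of Tuza's conjecture for weak saturation in hypergraphs}, arXiv:2504.03816.
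\bibitem{TZ} N. Terekhov and M. Zhukovskii, \emph{Weak saturation in graphs: a combinatorial approach}, arXiv:2305.11043.
\bibitem{Tuza} Zs. Tuza, \emph{Asymptotic growth of sparse saturated structures is locally determined}, Discrete Math. \textbf{108} (1992), 397--402.
\bibitem{Wat} M. E. Watkins, \emph{Connectivity of transitive graphs}, J. Combin. Theory \textbf{8} (1970), 23--29.
\bibitem{WC} J. D. Watson and T. S. Cubitt, \emph{Computational complexity of the ground state energy density problem}, Proc. STOC (2022).
\end{thebibliography}

\end{document}
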